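\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Gross-Pitaevskii equation at critical regularity]{\bf Unconditional global well-posedness for the 3D Gross-Pitaevskii equation down to the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gross-Pitaevskii equation on $\R^3$ is globally well-posed for arbitrary data in $1+H^s$, for every $s\ge 1/2$, with uniqueness in $C^0(\R,1+H^s)$. Pecher had obtained this for $s>5/6$. The critical exponent is included without any smallness or symmetry assumption. The proof also gives global well-posedness of the defocusing cubic Schr\"odinger equation in $H^{1/2}(\R^3)$, the endpoint of the range recently reached by Su and Zhao. The main step is an almost conservation law, valid for exponentially long times, for the energy of the solution truncated in the time frequency.
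\end{abstract}
\maketitle

\section{Introduction and main results}
We study the Gross-Pitaevskii equation
\begin{equation}\label{GP}
iv_t+\Delta v=(|v|^2-1)v,\qquad v(0)=v_0,\qquad v\to1\ \mbox{ as }|x|\to\infty,
\end{equation}
for $v:\R^{1+3}\to{\mathbb C}$. It models superfluids and Bose-Einstein condensates \cite{Gr}, \cite{P}. The perturbation $u=v-1$ solves
\begin{equation}\label{eq}
iu_t+\Delta u=F(u):=(\gamma+u)(|u|^2+2\gamma\Re u),\qquad u(0)=u_0,
\end{equation}
with $\gamma=1$. We keep the parameter $\gamma\in[0,1]$, because it changes under scaling and because $\gamma=0$ gives the defocusing cubic Schr\"odinger equation. Regular solutions conserve the energy
$$E(u)=\int|\nabla u|^2dx+\frac12\int(|u|^2+2\gamma\Re u)^2dx .$$
If $\gamma>0$, they need not conserve the $L^2$-norm.

Problem (\ref{GP}) was solved globally in $1+H^1$ by Bethuel and Saut \cite{BS} and in the energy space by G\'erard \cite{Ge}; see Gallo \cite{Ga} for other nonlinearities. Pecher \cite{Pe2}, who writes the complex conjugate equation, treated data of infinite energy. By the I-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1} he proved global well-posedness in $1+H^s$ for $s>5/6$, with unconditional uniqueness by an argument of Kato \cite{K}. We know of no later improvement for (\ref{GP}).

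More is known for $\gamma=0$, where mass conservation and Morawetz estimates are available. The condition $s>11/13$ of Bourgain \cite{B} was relaxed to $s>5/6$ \cite{CKSTT1}, $s>4/5$ \cite{CKSTT2}, $s>5/7$ \cite{D1} and $s>49/74$ \cite{Su}. Dodson \cite{D2} reached $s>1/2$ for radial data, and Su and Zhao \cite{SZ} recently proved global well-posedness and scattering for all data with $s>1/2$. They leave open the scaling critical case $s=1/2$, for which the theorem of Kenig and Merle \cite{KM} requires an a priori bound of the $\dot H^{1/2}$-norm.

We prove global well-posedness for both equations in the whole range, including the critical exponent.

\begin{theorem}\label{T1}
Let $\gamma\in\{0,1\}$, $s\ge1/2$ and $u_0\in H^s(\R^3)$. Then (\ref{eq}) has a unique global solution $u\in C^0(\R,H^s)\cap L^2_{loc}(\R,H^{s,6})$. On each bounded time interval it depends continuously on $u_0$ in these norms.
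\end{theorem}

The auxiliary space is not needed for uniqueness.

\begin{prop}\label{PU}
For $u_0\in H^{1/2}(\R^3)$ and $T>0$, problem (\ref{eq}) has at most one distributional solution in $C^0([0,T],H^{1/2}(\R^3))$.
\end{prop}

For $\gamma=0$ this is a theorem of Luo and Zheng \cite{LZ}; uniqueness for $s>1/2$ goes back to Furioli and Terraneo \cite{FT}. We give a proof which allows the lower order terms in $F$. The two statements together yield

\begin{theorem}\label{T2}
For every $s\ge1/2$ and every $v_0\in1+H^s(\R^3)$, problem (\ref{GP}) has exactly one solution in $C^0(\R,1+H^s(\R^3))$.
\end{theorem}

For $s<1/2$ the space $H^s$ is not contained in $L^3_{loc}$, so that the nonlinearity is no longer defined on the whole solution class. We make no claim about scattering. The proof uses $u_0\in L^2$, so it does not cover the homogeneous space $\dot H^{1/2}$.

Let us describe the argument. For $u_0\in H^{1/2}$ the energy carried by frequencies below $N$ is $o(N/\log N)$ along a sequence of dyadic $N$, because the harmonic series diverges. After rescaling, the energy below a frequency $K\sim\log N$ is small, and it has to be controlled for a time $e^{cK}$. Thus we need an almost conservation law for exponentially long times, and in the basic linear estimate we cannot lose more than one logarithm of the time. Lemma \ref{L2} is such an estimate. It rests on the fact that the mass of a function of bounded energy is transported slowly. We then cut the solution in the time frequency instead of the space frequency. Two waves of frequency $n$ have time frequency $n^2$, so that their product excites waves of frequency at most $\sqrt2n$ rather than $2n$. The dispersive gain in the product is large enough to pay for the factor $\sqrt2$. This gives exponential decay of the high frequencies, up to a square integrable remainder (Proposition \ref{Pexp}).

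Several ideas are borrowed. The modified energy is a variant of the one in \cite{CKSTT1}. Long-time estimates by induction on the frequency are due to Dodson, see \cite{D2}, and in bilinear form to Su and Zhao \cite{SZ}. The first step of Lemma \ref{L1} is a directional interaction identity in the spirit of Planchon and Vega \cite{PV} and of \cite{SZ}, where the mass of a fast wave is paired with the low frequency energy; we pair it with a truncated mass. The decomposition by time lags and level sets follows Keel and Tao \cite{KT}. Besov regularity in time was used for Schr\"odinger equations in \cite{Pe1}.

We now fix notation and collect some known facts. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, $L^qL^p$ for $L^q_tL^p_x$, and $L^p$ for $L^p_{t,x}$. The space $H^{s,p}$ has the norm $\|\la\nabla\ra^sf\|_p$. Dyadic numbers are $1,2,4,\dots$, and a free wave is a function $e^{it\Delta}f$. We often use that a function bounded by $|f_1|+|f_2|$ is a sum of two functions bounded by $|f_1|$ and $|f_2|$.

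Let $\zeta\in C_0^\infty((-2,2))$ be even and real, with $\zeta=1$ on $[-1,1]$. We denote by $\nu$ the variable dual to $t$. For $M\ge1$ let $P_{\le M}$ be the multiplier \emph{in time} with symbol $\zeta(\nu/M^2)$, and put $P_{>M}=1-P_{\le M}$, $P_M=P_{\le M}-P_{\le M/2}$. In space we use $\Pi_{\le M}=\zeta(|\nabla|/M)$ and $\Pi_{>M}=1-\Pi_{\le M}$. A time multiplier with integrable kernel is bounded in every norm that is invariant under time translations. For $\chi=1_{[0,T]}$ and $d>0$ define $\chi_d$ by $\widehat{\chi_d}=(1-\zeta(4\nu/d))\widehat\chi$. If the time frequencies of $H$ have distance at least $d$ from the support of the symbol of a time multiplier $Q$, then
\begin{equation}\label{bdry}
Q(\chi H)=Q(\chi_dH),\qquad\mbox{and}\qquad\|\chi_d\|_{L^q(\R)}\lesssim d^{-1/q}\ \mbox{ uniformly in }T.
\end{equation}

Let $Df(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}f(s)\,ds$. For dyadic $S$ put $t_S=S(\lfloor t/S\rfloor-1)$. Let $D_S$ and $D_0$ be the parts of this integral over $[t_{2S},t_S]$ and $[t_1,t]$. For dyadic $\tau$ put
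$$D_{\le\tau}=D_0+\sum_{1\le S<\tau}D_S,\qquad D_{>\tau}=\sum_{S\ge\tau}D_S .$$
On a \emph{grid interval} $J=[kS,(k+1)S)$ the function $D_Sf$ is a free wave. It depends only on $f$ on an interval $J'$ of length $S$ or $2S$, with $S\le t-s\le4S$ on $J\times J'$. For fixed $S$ the intervals $J'$ have bounded overlap.

A pair $(q,p)$ is admissible if $2\le q\le\infty$ and $\frac2q+\frac3p=\frac32$. For admissible pairs one has the Strichartz estimates \cite{KT}
$$\|e^{it\Delta}f_0+Df\|_{L^qL^p}\lesssim\|f_0\|_2+\|f\|_{L^{\tilde q'}L^{\tilde p'}}.$$
In one space dimension $\|e^{it\partial^2}f_0\|_{L^4L^\infty}\lesssim\|f_0\|_2$. If $f,g$ have frequencies $|\xi|\lesssim M$ and $|\xi|\sim N\gtrsim M$ respectively, then \cite{B}
\begin{equation}\label{bil}
\|e^{it\Delta}f\,e^{it\Delta}g\|_{L^2}\lesssim MN^{-1/2}\|f\|_2\|g\|_2 .
\end{equation}
By the Christ-Kiselev lemma \cite{CK}, an integral operator which is bounded from $L^{q_1}_t$ to $L^{q_2}_t$, $q_1<q_2$, with values in Banach spaces, stays bounded when its kernel is restricted to $s<t$.

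Section 2 contains the local theory and the proof of Proposition \ref{PU}. In Section 3 we deduce Theorem \ref{T1} from an a priori bound. Its proof consists of linear estimates (Section 4), the decay of high time frequencies (Section 5) and the almost conservation law (Section 6).

\section{Local well-posedness}
Put $\cS^s(J)=C^0(J,H^s)\cap L^2(J,H^{s,6})$. The following result is standard, cf.\ Cazenave and Weissler \cite{CW}.

\begin{theorem}\label{LWP}
Let $s\ge1/2$ and $u_0\in H^s$. There is a unique maximal solution of (\ref{eq}) on an interval $[0,T^*)$ which belongs to $\cS^s([0,T])$ for all $T<T^*$. It depends continuously on $u_0$, and $F(u)\in L^1([0,T],H^{1/2})$. If $T^*<\infty$, then $\|u\|_{L^5([0,T^*)\times\R^3)}=\infty$.
\end{theorem}
\begin{proof}
Let $N^s=L^1H^s+L^{10/7}H^{s,10/7}$ and $V^s=L^5\cap L^{10/3}H^{s,10/3}$. Then $\cS^s\subset V^s$. On an interval $J$ the fractional Leibniz rule gives
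\begin{align*}
\|F(u)\|_{N^s}&\lesssim(\|u\|_{L^5}^2+|J|)\|u\|_{\cS^s},\\
\|F(u)-F(v)\|_{N^s}&\lesssim(\|u\|_{V^s}^2+\|v\|_{V^s}^2+|J|)\|u-v\|_{\cS^s}.
\end{align*}
The $V^s$-norm of $e^{it\Delta}u_0$ is small for short $J$. So the Duhamel map is a contraction on a small ball of $\cS^s(J)$ around this function. If $T^*$ and the $L^5$-norm are finite, the first estimate, applied on finitely many subintervals, gives $F(u)\in N^s([0,T^*))$. Then $u(t)$ converges in $H^s$ as $t\to T^*$ and can be continued. Finally $\||u|^2u\|_{L^1H^{1/2}}\lesssim\|u\|^2_{L^4L^6}\|u\|_{L^2H^{1/2,6}}$ is finite, and the other terms of $F$ were already estimated in $L^1H^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PU}]
As in \cite{LZ} we compare a given solution $u$ with the solution $v$ of Theorem \ref{LWP}, and use a $B^{-1}_{\infty,\infty}$-norm of $w=u-v$. It suffices to show that $w=0$ for small $T\le1$. In this proof dyadic subscripts denote inhomogeneous Littlewood-Paley pieces in space. Let $n=n(T)$ be the norm of $f=F(u)-F(v)$ in
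$$L^2L^1+L^2B^{-1/2}_{6/5,2}+L^2H^{-1/2}\qquad\mbox{on }[0,T].$$
It is finite since $H^{1/2}\subset L^2\cap L^3$. Write $f=f^1+f^2+f^3$ accordingly. Put $d(t)=\sup_NN^{-1}\|w_N(t)\|_\infty$ and $c_M=M^{1/2}(\|v_M(0)\|_2+\|F(v)_M\|_{L^1L^2})$, so that $(c_M)\in\ell^2$. We claim that, for $M\le N$,
\begin{equation}\label{U1}
\begin{gathered}
\|w_N\|_{L^\infty L^2}\lesssim N^{1/2}n,\qquad\|d\|_{L^2_t}\lesssim n,\\
\|v_Mw_N\|_{L^2}\lesssim(M/N)^{1/4}c_MN^{1/2}n .
\end{gathered}
\end{equation}
The Strichartz and Bernstein inequalities give the first bound, and also the contributions of $f^2,f^3$ to the second. The contribution of $f^1$ to $d(t)$ is at most
$$C\sup_N\int N^{-1}\min(N^3,|t-s|^{-3/2})\|f^1(s)\|_1ds,$$
which is bounded by the maximal function of $\|f^1(\cdot)\|_1$.

For the third bound put $\theta=M/N$. Duhamel's formula for $v$ and (\ref{bil}) give $\|v_Me^{it\Delta}g_N\|_{L^2}\lesssim\theta^{1/2}c_M\|g_N\|_2$, which takes care of $f^3$. The source $(f^1+f^2)_N$ has norm $O(N^{1/2}n)$ in $L^2L^{6/5}$. Rescale so that $N=1$. Then each of the operators $v_MD_0$, $v_MD_S$ has norm $O(\theta^{1/2}c_M)$ from $L^2L^{6/5}$ to $L^2$. Moreover $D_S$ maps $L^2L^1$ and $L^2L^2$ to $L^2L^\infty$ with norms $O(S^{-1/2})$ and $O(S^{1/2})$, hence $L^2L^{6/5}$ with norm $O(S^{-1/6})$. So $v_MD_S$ also has norm $O(\theta^{-1/2}S^{-1/6}c_M)$. Summation over $S$ proves (\ref{U1}).

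Put $b_N(t)=N^{-1/2}\sum_{M\le N}\|v_Mw_N(t)\|_2$. By (\ref{U1}), $\|b_N\|_{L^2_t}$ is bounded by $n$ times a fixed $\ell^2$-sequence, and also by $C_NT^{1/2}n$. Thus $\|b\|_{L^2_t\ell^2}=o(1)n$ as $T\to0$. The sequence $e_N(t)=N^{1/2}(\|u_N\|_2+\|v_N\|_2)$ is bounded in $\ell^2$, and by continuity its tails are small uniformly in $t$.

Up to conjugation, the cubic part of $f$ is a sum of products of three factors $v$ or $w$, at least one of which is $w$. We decompose them and order the frequencies as $N_1\ge N_2\ge N_3$.

{\bf Case 1:} The lowest factor is $w$. The sum of these terms is bounded in $L^1_x$ by $C\sum_{N_1\ge N_2}(N_2/N_1)^{1/2}e_{N_1}e_{N_2}\min(d,N_2n)$. We use $d$ for large $N_2$ and $N_2n$ for the remaining $N_2$. The $L^2_t$-norm is then $o(1)n$.

{\bf Case 2:} The lowest factor is $v$, one factor is $w_N$, and the remaining one has frequency $N'\ge N/16$. The sum is bounded in $L^1_x$ by $C\sum(N/N')^{1/2}e_{N'}b_N\lesssim\|b\|_{\ell^2}$.

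{\bf Case 3:} As in Case 2, but $N'<N/16$. The sum over $N'$ of the remaining factor is bounded in $L^3_x$, and the product has frequency $\sim N$. So the sum is bounded in $B^{-1/2}_{6/5,2}$ by $C\|b\|_{\ell^2}$.

The same distinction as in Cases 2 and 3 gives $H^{1/2}\cdot H^{-1/2}\subset L^1+B^{-1/2}_{6/5,2}$. Hence the quadratic and linear parts of $f$ contribute $O(\|w\|_{L^2H^{-1/2}})$. Since $\|w(t)\|^2_{H^{-1/2}}\lesssim\sum_N\min(n(t)^2,N^{-2})$, we obtain for all small $T$
$$n(T)^2\lesssim\int_0^Tn(t)^2\log(2+1/n(t))\,dt .$$
Osgood's lemma gives $n=0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}
The following a priori bound is proved in Sections 4--6.

\begin{prop}\label{AP}
There are absolute constants $\eps\in(0,1)$ and $K_0$ with the following property. Let $K\ge K_0$ be dyadic, and let
$$e^{-\eps K}\le\kappa\le1,\qquad0\le\gamma\le\kappa,\qquad0\le T\le\eps\kappa^{-2}.$$
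If $u\in\cS^{1/2}([0,T])$ solves (\ref{eq}) and
\begin{equation}\label{data}
\|\min(|\xi|,K)\widehat{u_0}\|_2+\|\Pi_{\le4K}u_0\|_4+\kappa\|u_0\|_2+\||\xi|^{1/2}\widehat{u_0}\|_{L^2(|\xi|\ge K)}\le\eps,
\end{equation}
then $\|u\|_{L^5([0,T]\times\R^3)}\lesssim1+T^{1/5}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $A(N)=\|\min(|\xi|,N)\widehat{u_0}\|_2^2$. Then
$$\sum_{j\ge1}2^{-j}A(2^j)\lesssim\|u_0\|^2_{\dot H^{1/2}}<\infty,$$
so that $j2^{-j}A(2^j)\to0$ along a sequence $j\to\infty$. For such $j$ let $N=2^j$, let $K$ be dyadic with $j\le\eps K<2j$, and put $\kappa=K/N$. Then $\kappa\ge e^{-\eps K}$, $\kappa\to0$ and $\kappa A(N)\to0$.

The function $\kappa u(\kappa^2t,\kappa x)$ solves (\ref{eq}) with $\gamma\kappa$ in place of $\gamma$. For its data the first, third and fourth terms of (\ref{data}) equal
$$(\kappa A(N))^{1/2},\qquad\kappa^{1/2}\|u_0\|_2,\qquad\||\xi|^{1/2}\widehat{u_0}\|_{L^2(|\xi|\ge N)} .$$
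They tend to zero, and so does the second term, because $\|f\|_4^2\lesssim\|f\|_{\dot H^{1/2}}\|\nabla f\|_2$. We fix $j$ so large that Proposition \ref{AP} applies. It bounds the $L^5$-norm of $u$ on $[0,\min(T^*,\eps))$, so $T^*>\eps$ by Theorem \ref{LWP}. As $\eps$ does not depend on the data, iteration gives $T^*=\infty$. Negative times follow by considering $\bar u(-t)$.
\end{proof}

\section{Estimates for the linear equation}
From now on $K,\kappa,T$ are as in Proposition \ref{AP}, and $K$ is large. In $K^C$ the exponent is an absolute constant which may change from line to line. Put
$$\|f\|_\cE=\|\nabla f\|_2+\|f\|_4+\kappa\|f\|_2 .$$
The dual space $\cE'$ consists of the distributions $\dv G+f_1+\kappa f_2$, normed by the infimum of $\|G\|_2+\|f_1\|_{4/3}+\|f_2\|_2$. We call $w:\R^{1+3}\to{\mathbb C}$ a \emph{weight} if
$$\|w\|_{L^\infty\cE}+\|w_t\|_{L^\infty\cE'}+K^{-1}\|w_t\|_{L^\infty L^2}\le1 .$$
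This class is invariant under conjugation and time translation, and $\sup_w$ is the supremum over it. A function with these bounds on $[0,T]$ is regarded as a weight by extending it constantly in time.

We shall estimate $w\phi$ for solutions $\phi$ with source $f=w'g$. \emph{Rescaling from frequency $M$} means composing all functions with $(t,x)\mapsto(t/M^2,x/M)$, and multiplying weights and $g$ by $M^{-1}$ and $f$ by $M^{-2}$. This multiplies $\|w\phi\|_{L^2}$, $\|g\|_{L^2}$, the Strichartz norms of $\phi$ and the dual Strichartz norms of $f$ by the same factor. A rescaled weight is called an \emph{$M$-weight}. It satisfies $w_t=\dv G+h$, where
\begin{equation}\label{Mw}
e:=|\nabla w|^2+|w|^4+|G|^2+|wh|,\qquad\|e(t)\|_1+\|w(t)\|_6^2\lesssim M^{-1},
\end{equation}
and also $\|w(t)\|_2^2\le M\kappa^{-2}$.

Fix $\varpi\in C_0^\infty((\frac1{16},16))$ with $0\le\varpi\le1$ and $\varpi=1$ on $[\frac18,8]$. Put $\Pi=\varpi(|\nabla|)^2$ and $U(t)=e^{it\Delta}\Pi$. The kernel of $U(t)$ is
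\begin{equation}\label{ker}
\frac c{|x|}\int_\R e^{i(k|x|-k^2t)}k\,\varpi(|k|)^2dk .
\end{equation}
By nonstationary phase it is $O(\la t\ra^{-10})$ for $|x|\le|t|/16$.

We say that a time multiplier $Q$ \emph{localizes at $M$} if its symbol is smooth and supported in $M^2/16\le|\nu|\le16M^2$, and its kernel has $L^1$-norm $O(1)$. After rescaling from $M$ we have
\begin{equation}\label{split}
QD=DQ=(D\Pi+\cG)Q .
\end{equation}
Here $\cG$ has the symbol $-(1-\varpi(|\xi|)^2)/(\nu+|\xi|^2)$, smoothly cut off to $\frac1{32}\le|\nu|\le32$. Its kernel is $O(\la t\ra^{-2}|x|^{-1}\la x\ra^{-4})$. Hence, for $6/5\le p_0\le2\le p\le6$,
\begin{equation}\label{loc}
\|\cG f(t)\|_p+\|D_0\Pi f(t)\|_p\lesssim\int\la t-s\ra^{-2}\|f(s)\|_{p_0}ds .
\end{equation}

\begin{lemma}\label{L1}
Let $w,w'$ be $M$-weights and $\lambda,\lambda'>0$. Let $J,J'$ be intervals with $|t-s|\sim S\ge1$ on $J\times J'$. Then the operator
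$$g\mapsto w1_{|w|>\lambda}\int_{J'}U(t-s)\big(w'1_{|w'|>\lambda'}g\big)(s)\,ds$$
from $L^2(J'\times\R^3)$ to $L^2(J\times\R^3)$ has norm
$$\lesssim(MS)^{-1}(\lambda^{-2}+|J|)^{1/2}(\lambda'^{-2}+|J'|)^{1/2}.$$
\end{lemma}
\begin{proof}
Put $\rho=\Theta(|w|^2)$ with $\Theta(y)=y^2/(y+\lambda^2)$. Then $|w|^21_{|w|>\lambda}\le2\rho$ and $\rho\le\lambda^{-2}|w|^4$. We have $0\le\Theta'\le1$, $y\Theta'^2\le2\Theta$ and $|y\Theta''|\le2$. So the chain rule gives
$$\rho_t=\dv j+O(e),\qquad j=2\Theta'(|w|^2)\Re(\bar wG),\qquad|j|\lesssim(\rho e)^{1/2}.$$
Divide $\R^3$ into cubes $\Box$ of side $S^{1/2}$ and put
$$m_\Box=\int_J\int_{2\Box}(|J|^{-1}\rho+e)\,dxdt,\qquad\mbox{so that}\qquad\sum_\Box m_\Box\lesssim M^{-1}(\lambda^{-2}+|J|).$$
Let $\theta$ be a cutoff which equals $1$ on $\Box$ and is supported in $2\Box$, with $|\nabla\theta|\lesssim S^{-1/2}$. Since $|J|\lesssim S$,
\begin{equation}\label{transp}
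(\theta^2\rho)_t=\dv(\theta^2j)+h_\Box,\qquad\|h_\Box\|_{L^1(J\times\R^3)}+\sup_{t\in J}\|\theta^2\rho\|_1\lesssim m_\Box .
\end{equation}

{\bf 1.} Let $\vartheta$ be a unit vector and $H(t,z)=\int_{1/16}^{16}e^{i(kz-k^2t)}c(k)\,dk$. We claim that
\begin{equation}\label{plane}
\int_J\int\theta^2\rho\,|H(t,\vartheta\cdot x)|^2dxdt\lesssim m_\Box\|c\|_{L^2}^2 .
\end{equation}
Let $\Lambda<\infty$ be the supremum of the left side over $\|c\|_{L^2}=1$, and take such a $c$. Define $H_y$ like $H$ with $e^{-yk}c(k)$ in place of $c(k)$, and put
$$\Phi(t,z)=\int_z^\infty\int_0^\infty|H_y(t,z')|^2dydz' .$$
The $y$-integral produces the bilinear symbol $(k+k')^{-1}$. Therefore $\Phi_t=|H|^2$, and clearly $0\le\Phi\lesssim1$. We multiply (\ref{transp}) by $\Phi(t,\vartheta\cdot x)$ and integrate by parts. This bounds the left side of (\ref{plane}) by
$$Cm_\Box+\int_0^\infty\int_J\int\theta^2|j||H_y|^2dxdtdy\lesssim m_\Box+(m_\Box\Lambda)^{1/2}\int_0^\infty e^{-y/8}dy ,$$
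where we used $\|H_y\|_{L^\infty}\lesssim e^{-y/16}$ and Cauchy-Schwarz. Thus $\Lambda\lesssim m_\Box$.

{\bf 2.} Define $\rho'$ and $m'_\Box$ in the same way from $w',\lambda',J'$. We must estimate the pairing of $\rho^{1/2}\tilde g$ with $\int_{J'}U(t-s)\rho'^{1/2}g\,ds$. We split it over pairs of cubes $\Box\ni x$, $\Box'\ni y$. Write the difference of their centers as $d\vartheta$ with $d\ge0$, $|\vartheta|=1$. If $d\le cS$ with $c$ small, or if $S$ is bounded, the kernel is $O(S^{-10})$. By Cauchy-Schwarz the sum of all these pairs satisfies the required bound.

For the other pairs, the function $|z|^{-1}e^{ik(|z|-\vartheta\cdot z)}$ has derivatives of order $i$ of size $O(S^{-1-i/2})$ for $|z-d\vartheta|\lesssim S^{1/2}$ and $|k|\le16$. On $\Box-\Box'$ it is therefore a Fourier series $\sum_{l\in{\mathbb Z}^3}c_l(k)e^{il\cdot z/\sqrt S}$ with $|c_l(k)|\lesssim S^{-1}\la l\ra^{-4}$. We insert this into (\ref{ker}) with $z=x-y$. For each $l$ and $k$ the integrals over $(t,x)$ and $(s,y)$ separate. Cauchy-Schwarz in $k$ and the dual of (\ref{plane}), with directions $\pm\vartheta$, bound the contribution of the pair by
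$$CS^{-1}(m_\Box m'_{\Box'})^{1/2}\|\tilde g\|_{L^2(J\times\Box)}\|g\|_{L^2(J'\times\Box')} .$$
Now sum over $\Box$ and $\Box'$ by Cauchy-Schwarz.
\end{proof}

We fix $\beta=0.249$. With a supremum over all bounded intervals, define
$$\omega(y)=y^\beta+y^{1/2},\qquad\|g\|_{\tau,p}=\sup_J\frac{\|g\|_{L^2(J,L^p)}}{\omega(|J|/\tau)} .$$

\begin{lemma}\label{L2}
Let $w,w'$ be $M$-weights, $\tau$ dyadic, $\ell=\log(2\tau)$ and $\eta=(\ell/M)^{1/4}+\ell/M$. Then
\begin{align}
\|wD_{\le\tau}\Pi(w'g)\|_{L^2}&\lesssim\eta\|g\|_{L^2},\label{ret}\\
\|we^{it\Delta}\varpi(|\nabla|)f\|_{L^2(J\times\R^3)}&\lesssim\eta^{1/2}\|f\|_2\qquad\mbox{if }|J|\le\tau,\label{hom}\\
\|wD_{\le\tau}\Pi(w'g)\|_{\tau,2}&\lesssim\eta\|g\|_{\tau,2}\qquad\quad\mbox{if }\ell\le M.\label{mor}
\end{align}
The first two estimates also hold for $\tau=\infty$, with $\ell=\log(2M/\kappa)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the supremum over $w,w'$ of the operator norm in (\ref{ret}). It is finite by Bernstein's inequality. By a $TT^*$ argument, (\ref{hom}) holds with the constant $(2\Lambda)^{1/2}$.

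Fix $S<\tau$. Split $w=\sum_{i\ge0}w^i$, where $w^0$ is the part on which $S^{1/2}|w|>1$, and $w^i$, $i\ge1$, is the part on which $2^{-i}<S^{1/2}|w|\le2^{1-i}$. Split $w'$ in the same way. Then
\begin{equation}\label{levels}
\|w^iD_S\Pi w'^j\|_{L^2\to L^2}\lesssim\min(2^{i+j}M^{-1},b_ib_j),
\end{equation}
where $b_0=\Lambda^{1/2}$ and $b_i=2^{-i}$ for $i\ge1$. The first bound is Lemma \ref{L1}. For the second we factor through $L^2(\R^3)$ on each pair $J,J'$, using (\ref{hom}) for level zero and the supremum of the weight for the other levels.

For fixed $i\ge1$ the sets which carry $w^i$ have bounded overlap as $S$ varies. So summing (\ref{levels}) over $S$ costs a factor $\ell^{1/2}$ for each index equal to zero, and nothing otherwise. Using (\ref{loc}) for $D_0$ and summing over $i,j$, we find
$$\Lambda\lesssim\ell/M+(\ell/M)^{1/2}\Lambda^{1/4}+M^{-1/4}.$$
Hence $\Lambda\lesssim\eta$. For $\tau=\infty$ note that the dispersive estimate gives $\|wD_S\Pi w'\|_{L^2\to L^2}\lesssim S^{-1/2}M\kappa^{-2}$. So the terms with $S\ge(M/\kappa)^4$ contribute $O(1/M)$.

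To prove (\ref{mor}), let $\|g\|_{\tau,2}=1$ and let $J_0$ have length $S_0$. If $S_0\ge1$, the sum of $D_0$ and the $D_S$ with $S<\min(S_0,\tau)$ only involves $g$ on a fixed multiple of $J_0$, so (\ref{ret}) applies to it. If $S_0<1$, then $D_0$ contributes $O(M^{-1}S_0^{1/2}\tau^{-\beta})$ by (\ref{loc}). For $S_0\le S<\tau$ we define the levels of $w$ with $S_0$ in place of $S$. On $J_0$ the bound (\ref{levels}) becomes
$$\min\big(2^{i+j}M^{-1}(S_0/S)^{1/2},2^{-i-j}\big).$$
Fix $\theta\in(2\beta,\frac12)$. The sum over $i,j$ is $O(M^{-\theta}(S_0/S)^{\theta/2})$. We multiply by $\|g\|_{L^2(J'\times\R^3)}\lesssim(S/\tau)^\beta$ and sum over $S$. The result is $O(M^{-\theta}(S_0/\tau)^\beta)$, and $M^{-\theta}\lesssim\eta$.
\end{proof}

Let $(q_0,p_0)$ be an admissible pair with $2<q_0\le20/9$. It will be chosen in Section 6, and no exponent in $K^C$ depends on it. Put
$$\|\phi\|_X=\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^{q_0}L^{p_0}}+\sup_w\|w\phi\|_{L^2},\qquad\cN=L^1L^2+L^{10/7}.$$

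\begin{lemma}\label{LS}
Let $w$ be a weight, $M$ dyadic, and $\phi=e^{it\Delta}f_0+D(wg+f)$.

(a) If $\eta_M:=(M^{-1}\log(2M/\kappa))^{1/4}\le1$, then
$$\|P_{>M}\phi\|_X\lesssim\|\widehat{f_0}\|_{L^2(|\xi|\ge M)}+\eta_M^{1/2}\|g\|_{L^2}+\|f\|_\cN .$$

(b) If $Q$ localizes at $M\le4K$ and $g$ vanishes for $t\notin[0,T]$, then
$$\|Q\phi\|_{L^\infty L^2\cap L^2L^6}+\sup_{w'}\|w'Q\phi\|_{L^2}\le K^C\big(\|\widehat{f_0}\|_{L^2(|\xi|\ge M/4)}+\|g\|_{L^2}+\|f\|_\cN\big).$$
\end{lemma}
\begin{proof}
The contributions of $f_0$ and $f$ to the unweighted norms are bounded by the Strichartz estimates. For the other terms in (a) write $P_{>M}=\sum_{M'>M}P_{M'}$, rescale from $M'$ and use (\ref{split}). The part $\cG$ has norm $O(M'^{-1/2})$ by (\ref{Mw}) and (\ref{loc}). The part $D\Pi$ has norm $O(\eta_{M'}^{1/2})$ by Lemma \ref{L2} with $\tau=\infty$. Here we use (\ref{ret}) if there is a weight on both sides. Otherwise we combine (\ref{hom}) or its dual with a Strichartz estimate and the Christ-Kiselev lemma. Finally $\sum_{M'>M}\eta_{M'}^{1/2}\lesssim\eta_M^{1/2}$.

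The same argument, now with $\eta\lesssim K$, gives (b) except for the $L^2L^6$-norm of $D\Pi(wg)$. For $D_0$ and for each $D_S$ this norm is at most $K^C\|g\|_{L^2}$, by (\ref{loc}), the dual of (\ref{hom}) and the endpoint Strichartz estimate. Up to the end of the source interval only $O(K)$ values of $S$ contribute, and afterwards $D\Pi(wg)$ is a free wave.
\end{proof}

The next two lemmas are used where powers of $K$ may be lost. On $J\times\R^3$ put
$$\|\phi\|_{Z(J)}=\|\phi\|_{L^\infty_xL^2_t}+\|\phi\|_{L^4_tL^\infty_x}+\|\phi\|_{L^\infty}.$$

\begin{lemma}\label{LZ}
If $|t-s|\sim S\ge1$ on $J\times J'$, then
$$\Big\|\int_{J'}U(t-s)f(s)\,ds\Big\|_{Z(J)}\lesssim\min\big(S^{-1}\|f\|_{L^1_xL^2_t},\,S^{-3/4}\|f\|_{L^2_tL^1_x}\big).$$
\end{lemma}
\begin{proof}
For the first bound it suffices, by Minkowski's inequality, to consider a point source $f(s)\delta_y$. The region $|x-y|\le cS$ is negligible. Elsewhere (\ref{ker}) shows that the integral equals $|x-y|^{-1}H(t,|x-y|)$. Here $H$ is a one-dimensional free wave with frequencies $|k|\sim1$ and $\|H(0)\|_2\lesssim\|f\|_{L^2_s}$. Its three norms are bounded by Plancherel's theorem in $t$, the one-dimensional Strichartz estimate and Bernstein's inequality.

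In particular the operator maps $L^1_xL^2_t$ to $L^2_tL^\infty_x$ with norm $O(S^{-3/4})$. Duality gives the $L^\infty_xL^2_t$ part of the second bound. The other two parts follow from the dispersive estimate.
\end{proof}

\begin{lemma}\label{LW}
Let $w$ be an $M$-weight, $|J|\le e^{4K}$, $W(x)=\sup_{t\in J}|w(t,x)|$ and $0<\lambda\le|J|^{-1/2}$. Then
$$\int\min(\lambda^2W^2,W^4)\,dx\lesssim K^2 .$$
\end{lemma}
\begin{proof}
The duality of $\cE$ and $\cE'$ and the $L^2$-bound for $w_t$ give
$$\|w(t)-w(s)\|_2^2\lesssim\min(|t-s|,K^2|t-s|^2)$$
for weights, and hence for $M$-weights. Divide $J$ into $2^k$ equal intervals. The largest increment of $w(\cdot,x)$ over these intervals has $L^2_x$-norm at most $C|J|^{1/2}\min(1,K^2|J|2^{-k})^{1/2}$. Summing over $k$, we get $W\le|w(\inf J)|+W'$ with $\|W'\|_2\lesssim K|J|^{1/2}$. The integrand is at most $C(|w(\inf J)|^4+\lambda^2W'^2)$.
\end{proof}

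We can now define the main spaces. With an absolute constant $C_0$, fixed in the next proof, put
\begin{align*}
[\phi]_\tau&=\|\phi\|_{\tau,6}+\tau^{1/6}\|\phi\|_{L^\infty L^3}+\tau^{\beta/2}\sup_{|J|=\tau}\|\phi\|_{L^4(J\times\R^3)},\\
\|\phi\|_{A_\tau}&=\sup_w\|w\phi\|_{\tau,2}+K^{-C_0}[\phi]_\tau,\\
\|\phi\|_R&=\sup_w\|w\phi\|_{L^2}+K^{-C_0}\|\phi\|_{L^2L^6},\qquad Y_\tau=A_\tau+R .
\end{align*}
The space $A_\tau$ is meant for radiation produced at the rate $1/\tau$, and $R$ for waves which come from the data. These norms are invariant under time translations. They increase with $\tau$, and change by a bounded factor when $\tau$ is doubled. They are also monotone in $|\phi|$. So in a decomposition of $\phi\in Y_\tau$ we may assume, losing a factor $2$, that both parts are bounded by $|\phi|$.

\begin{prop}\label{PB}
Let $Q$ localize at a dyadic $M\le4K$. Let $\tau$ be dyadic with $\eta:=(M^{-1}\log(2\tau M^2))^{1/4}\le1$. Let $f$ be a sum of at most $K^4$ terms, each vanishing for $t\notin[0,T]$ and each of one of the following types.
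\begin{itemize}
\item[(I)] The term is $w(g+g')$ with a weight $w$. It is also bounded by $|w_1w_2\phi|$ with weights $w_1,w_2$ and $\|\phi\|_{L^\infty L^2}\lesssim1$. Its size is $\|g\|_{\tau,2}+\|g'\|_{L^2}$.
\item[(II)] The term is $vg$ with $\|v\|_{L^\infty L^2}\lesssim1$ and $\|v\|_{L^\infty L^3}\lesssim\mu$, where $\tau^{-1/6}\le\mu\le1$. Its size is $\mu^{3/4}\|g\|_{\tau,2}$.
\end{itemize}
Let $\Gamma_1,\Gamma_2$ be the sums of the sizes for the two types, and $\Lambda=1+\|QDf\|_{L^\infty L^2}$. Then
$$\|QDf\|_{Y_\tau}\lesssim\eta\Gamma_1+K^C\Gamma_2+K^C\Lambda(1+\Gamma_1+\Gamma_2)^{1/2}.$$
\end{prop}
\begin{proof}
We rescale from $M$ and write $\tau$ for $\tau M^2$. The estimates with the constant $\eta$ are invariant, and all others change by at most a factor $K^C$. By (\ref{split}),
$$QDf=(\cG+D_{\le\tau}\Pi)Qf+D_{>\tau}\Pi Qf .$$
Since $Qf$ is an average of translates of $f$, we may omit $Q$ in the first part. It is treated in steps 2 and 3, and the second part in step 4.

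{\bf 1.} Let $S\le\tau$. Suppose that on each grid interval $J$ of length $S$ the function $\phi$ is a free wave with
\begin{equation}\label{piece}
\|\phi\|_{L^\infty(J,L^2)}+S^{1/4}\|\phi\|_{L^4(J,L^6)}+S^{1/6}\|\phi\|_{L^\infty(J,L^3)}\le c_J,
\end{equation}
and that $\sum_{J\subset J_0}c_J^2\le\omega(|J_0|/\tau)^2$ for all intervals $J_0$. We claim that $[\phi]_\tau\lesssim1$.

Indeed $c_J\lesssim(S/\tau)^\beta$. The bound for $\|\phi\|_{\tau,6}$ follows from the Strichartz estimate on intervals longer than $S$, and from the $L^4L^6$-bound on shorter ones, as $\beta<1/4$. The $L^\infty L^3$-bound holds because $\beta>1/6$. Interpolation between $L^4L^6$ and $L^4L^3$ gives $\|\phi\|^4_{L^4(J\times\R^3)}\lesssim S^{-1/2}c_J^4\lesssim\tau^{-2\beta}c_J^2$, which can be summed.

We also note, by interpolation with $L^4L^3$ and $L^\infty L^2$, that for a free wave
\begin{equation}\label{xy}
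\|\phi\|_{L^\infty L^2}\le x,\quad\|\phi\|_{Z(J)}\le yS^{-1/2}\quad\Longrightarrow\quad\mbox{(\ref{piece}) with }c_J\lesssim x+(xy)^{1/2}.
\end{equation}

{\bf 2.} Consider a term of type (I). The weighted parts of the norms of $A_\tau$ and $R$ are bounded by $C\eta\|g\|_{\tau,2}$ and $C\eta\|g'\|_{L^2}$, by Lemma \ref{L2} and (\ref{loc}). The $L^2L^6$-norm produced by $g'$ is at most $K^C\|g'\|_{L^2}$, as in Lemma \ref{LS}(b). It remains to bound the contribution of $g$ to $[\,\cdot\,]_\tau$ by $K^C\|g\|_{\tau,2}$.

For $6/5\le p\le2$, (\ref{loc}) gives
\begin{equation}\label{locm}
[\cG f]_\tau+[D_0\Pi f]_\tau+\|\cG f\|_{\tau,3}+\|D_0\Pi f\|_{\tau,3}\lesssim\|f\|_{\tau,p},
\end{equation}
because $\int\la t-s\ra^{-2}\|f(s)\|_pds$ obeys the same bounds on intervals as $\|f(t)\|_p$ and is $O(\tau^{-\beta}\|f\|_{\tau,p})$ pointwise.

For $D_S$ put $g_J=\|g\|_{L^2(J'\times\R^3)}$ and $W=\sup_{J'}|w|$. Split the source on $J'$ according to whether $W>S^{-1/2}$ or not. Both parts generate free waves of $L^2$-norm $O(g_J)$, by the dual of (\ref{hom}). By Lemma \ref{LW} the first part has norm $O(KS^{1/2}g_J)$ in $L^1_xL^2_t$, so Lemma \ref{LZ} and (\ref{xy}) apply to it. The second part has norm $O(Kg_J)$ in $L^{4/3}_xL^2_t$. We interpolate the first bound of Lemma \ref{LZ} with the bound $O(S^{1/2})$ from $L^2$ to $L^\infty L^2\cap L^4L^3$. This shows that the second wave has norm $O(KS^{-1/4}g_J)$ in $L^\infty L^4\cap L^4L^6$ on $J$, and hence $O(KS^{-1/6}g_J)$ in $L^\infty L^3$. So (\ref{piece}) holds with $c_J\lesssim Kg_J$, and step 1 applies.

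There are $O(K)$ values of $S$, and $\eta\gtrsim K^{-1/4}$. We fix $C_0$ so large that $K^{-C_0}$ times the losses in this step is at most $\eta$.

{\bf 3.} For a term of type (II), the operators $\cG$ and $D_0$ are covered by (\ref{locm}) with $p=6/5$. Let $\phi=D_S\Pi(vg)$. On a grid interval $J$ the Strichartz and dispersive estimates give, up to factors $K^C$,
$$\|\phi(t)\|_2\lesssim\mu g_J,\qquad\|\phi(t)\|_6\lesssim\mu S^{-1/2}g_J,\qquad\|\phi(t)\|_\infty\lesssim S^{-1}g_J .$$
Thus (\ref{piece}) holds with $c_J=K^C\mu g_J$. For $J_0\subset J$ we use either (\ref{hom}), or H\"older's inequality with both factors in $L^4_x$, and obtain
$$\|w\phi\|_{L^2(J_0\times\R^3)}\le K^C\min\big(\mu,\mu^{1/2}(|J_0|/S)^{1/2}\big)g_J\le K^C\mu^{3/4}(|J_0|/S)^{1/4}g_J .$$
On longer intervals we sum the squares. Hence $\|\phi\|_{A_\tau}\le K^C\mu^{3/4}\|g\|_{\tau,2}$, and we sum over $S$.

{\bf 4.} On each grid interval $J$ of length $\tau$ the function $\psi=D_{>\tau}\Pi Qf$ is a free wave. This wave equals $\Pi QDf$ at time $t_\tau$, so its $L^2$-norm is at most $K^C\Lambda$. With $\Gamma=1+\Gamma_1+\Gamma_2$ we claim that
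\begin{equation}\label{old}
\|\psi\|_{Z(J)}\le K^C\Gamma\tau^{-1/2}.
\end{equation}
Consider a translate of one term of $f$. It is supported in a time interval of length at most $e^{4K}$. This interval meets the source interval $J'$ of $D_S$ for only $O(K)$ values $S\ge\tau$. Let $J''$ be the intersection.

For type (I) put $W=\sup_{J''}\max(|w|,|w_1|,|w_2|)$. We use the first description of the term where $W>S^{-1/2}$, and the second one elsewhere. By Lemma \ref{LW} its norm in $L^1_xL^2_t$ on $J''$ is at most
$$K^CS^{1/2}\big((S/\tau)^{1/2}(\|g\|_{\tau,2}+\|g'\|_{L^2})+1\big).$$
For type (II) the norm in $L^2_tL^1_x$ is at most $K^C(S/\tau)^{1/2}\|g\|_{\tau,2}$, and $S^{-1/4}\le\mu^{3/4}$. In both cases Lemma \ref{LZ} gives an acceptable contribution to (\ref{old}).

By (\ref{xy}) and step 1 with $S=\tau$ we have $[\psi]_\tau\le K^C\Lambda\Gamma^{1/2}$. By (\ref{hom}), $\|w\psi\|_{L^2(J\times\R^3)}\le K^C\Lambda$, which suffices for intervals longer than $\tau$. Finally let $J_0\subset J$ and $y=\Gamma^{1/2}(|J_0|/\tau)^{1/4}$. We show that $\|w\psi\|_{L^2(J_0\times\R^3)}\le K^C\Lambda y$. This is clear if $y\ge1$. Otherwise we split $\R^3$ according to whether $\sup_{J_0}|w|$ exceeds $\lambda=y|J_0|^{-1/2}$. Lemma \ref{LW} and (\ref{old}) give the bound
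$$K^C\big(\lambda|J_0|^{1/2}\Lambda+\lambda^{-1}\Gamma\tau^{-1/2}\big)=K^C(\Lambda+1)y .$$
Thus $\|\psi\|_{A_\tau}\le K^C\Lambda\Gamma^{1/2}$.
\end{proof}

\section{Estimates for high time frequencies}
Let $u$ be as in Proposition \ref{AP}. We extend it to all times by the free evolution, so that
$$u=e^{it\Delta}u_0+D(\chi F(u)),\qquad\chi=1_{[0,T]} .$$
Put
$$a=P_{\le K}u,\qquad r=P_{>K}u .$$
Our modified energy is $E(a)$. Let $\delta\in(0,1)$ be a small absolute constant; we choose first $\delta$, then $\eps$, and $K_0$ last. Until the last step of Section 6 we assume
\begin{equation}\label{H}
\sup_{0\le t\le T}\|a(t)\|_\cE\le1,\qquad K\|r\|_X\le1,\qquad\|r\|_{L^5}\le\delta .
\end{equation}

We start with some consequences of (\ref{H}). Since $F(0)=0$ and
\begin{equation}\label{Fd}
|F(z)-F(z')|\lesssim(\kappa^2+|z|^2+|z'|^2)|z-z'|,
\end{equation}
we can write $\chi F(u)=f_1+f_2$, where $f_1$ is $O(1)$ in $L^\infty(L^2\cap\cE')$ and
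$$\|f_2\|_{L^2L^{6/5}}\lesssim\|r\|_{L^5}^2\|r\|_{L^{10}L^{30/13}}\lesssim\delta^2/K .$$
By Bernstein's inequality in time, $\|P_{\le K}f_2\|_{L^\infty\dot H^{-1}}\lesssim\delta^2$. We have
\begin{equation}\label{eqa}
ia_t+\Delta a=P_{\le K}(\chi F(u)).
\end{equation}
The time frequencies of $a$ are at most $2K^2$, so this equation is elliptic for $|\xi|\ge4K$. More precisely, the symbol $\zeta(\nu/2K^2)|\xi|^2/(\nu+|\xi|^2)$ has a time kernel $O(K^2\la K^2t\ra^{-2})$, uniformly in such $\xi$. Hence
\begin{equation}\label{ell}
\|\nabla\Pi_{>4K}a\|_{L^\infty L^2}\lesssim\|\Pi_{>4K}P_{\le K}(\chi F(u))\|_{L^\infty\dot H^{-1}}\lesssim K^{-1}+\delta^2 .
\end{equation}
The quantity $\|\nabla\Pi_{\le4K}u\|_2+\kappa\|u\|_2$ is $O(1)$ on $[0,T]$ and is preserved by the free evolution. We combine this with (\ref{eqa}), (\ref{ell}) and the inequality $\|f\|_2\lesssim M^{-1}\|\nabla f\|_2+M\|f\|_{\cE'}$, $M\ge1$. For all $t\in\R$ and $M\ge1$ we obtain
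\begin{equation}\label{abd}
\|\nabla a\|_2+\kappa\|a\|_2+\|a_t\|_{\cE'}+K^{-1}\|a_t\|_2+M\|P_{>M}a\|_2\lesssim1 .
\end{equation}
The same inequality gives $\|a(t)-a(s)\|_{H^1}\lesssim\la t-s\ra$, so $\|a(t)\|_4\lesssim1+{\rm dist}(t,[0,T])$. Therefore
\begin{equation}\label{isw}
\mbox{on $[0,T]$, the time convolution $k*a$ is $O(\|\la s\ra k\|_{L^1})$ times a weight.}
\end{equation}
This applies to all the pieces of $a$ used below. Finally, by (\ref{Fd}) and $\kappa^2T\le\eps$,
\begin{equation}\label{Fr}
\chi(F(u)-F(a))=wg+f,\qquad\|g\|_{L^2}\lesssim K^{-1},\quad\|f\|_\cN\lesssim(\eps+\delta^2)K^{-1},
\end{equation}
with a weight $w$.

\begin{lemma}\label{LR}
Let $Q$ localize at a dyadic $M\in[16,4K]$. Let $\|H\|_{L^\infty L^2}\le K^4$, and suppose that the time frequencies of $H$ have distance at least $1$ from the support of the symbol of $Q$. Put $f=\chi(|a|^2a-H)$. Then
$$\|Qu-QDf\|_R+\|QDf\|_{L^\infty L^2}\le K^C .$$
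\end{lemma}
\begin{proof}
Let $F_2(z)=F(z)-|z|^2z$ and $a'=P_{\le1}a$. The difference $\chi F(u)-f$ is the sum of (\ref{Fr}), of $\chi(H+F_2(a'))$, and of
$$\chi(F_2(a)-F_2(a'))=O\big(\chi(\kappa+|a|+|a'|)\,\kappa|P_{>1}a|\big).$$
By (\ref{bdry}) the second term may be replaced by one of norm $O(K^4)$ in $L^1L^2$. For the third we use (\ref{isw}), $\|\chi\kappa P_{>1}a\|_{L^2}\lesssim1$ and $\|\chi\kappa^2P_{>1}a\|_{L^1L^2}\lesssim1$. Lemma \ref{LS}(b) and (\ref{data}) now bound $Qu-QDf$ in $R$ and in $L^\infty L^2$. Moreover $\|Qu\|_{L^\infty L^2}\lesssim1$ by (\ref{H}) and (\ref{abd}).
\end{proof}

We first treat polynomially long times.

\begin{lemma}\label{Lpol}
There is an absolute constant $C_1$ with the following property. Let $B\in{\mathbb N}$ and $0<c\le1$, and let $K$ be large depending on $B$ and $c$. If $Q$ is a time multiplier whose kernel has total variation $O(1)$ and whose symbol vanishes for $|\nu|\le K^c$, then $\|Qa\|_{Y_{K^B}}\le K^{C_1}$.
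\end{lemma}
\begin{proof}
Put $\tau=K^B$ and $y_M=\|P_{>M}a\|_{Y_\tau}$. By (\ref{abd}), $y_M\lesssim\tau^{1/2}$. Let $M\in[K^{c/4},K/2]$ be dyadic. Then $P_{>M}a=\sum_{M<M'\le K}P_{M'}u$. To each summand we apply Lemma \ref{LR} with $H=|P_{\le M/4}a|^2P_{\le M/4}a$. The resulting $f$ consists of three products of $\chi P_{>M/4}a$ with two weights, up to constants and conjugation. They are of type (I), with $\Gamma_1\lesssim y_{M/4}$. In Proposition \ref{PB} we have $\eta\lesssim(B\log K)^{1/4}K^{-c/16}$. Since $K^Cy^{1/2}\le K^{-1}y+K^{2C+1}$, we get
$$y_M\le K^{-c/20}y_{M/4}+K^C$$
with $C$ independent of $B$ and $c$. After $O(B/c)$ iterations this gives $y_M\lesssim K^C$ for $M\sim K^{c/3}$. For such $M$ we have $Qa=QP_{>M}a$.
\end{proof}

In particular $Qa=\phi'+\phi''$, where $|\phi'|,|\phi''|\le|Qa|$ and, with $C$ independent of $B$,
\begin{equation}\label{tiny}
\|\phi'\|_{L^\infty L^3}\le K^{C-B/6},\qquad\sup_w\|w\phi''\|_{L^2}+\|\phi''\|_{L^2L^6}\le K^C .
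\end{equation}

The passage to exponentially long times depends on an elementary inequality. Put $\alpha=1.01$. For $x_1\ge x_2\ge x_3\ge0$ we have
\begin{equation}\label{num}
(x_1^2+x_2^2+x_3^2)^{\alpha/2}\le\max\big\{x_1^\alpha+\tfrac13x_2^\alpha,\ (\tfrac12+\beta)(x_1^\alpha+x_2^\alpha)\big\}+\tfrac14x_3^\alpha .
\end{equation}
To see this let $x_1=1$. The left side is a convex function of $(x_2^\alpha,x_3^\alpha)$. We use the first entry of the maximum for $x_2^\alpha\le0.6$ and the second for $x_2^\alpha\ge0.6$, so it suffices to check the vertices of two polygons. At $(0,0)$ there is equality. At $(0.6,0)$, $(0.6,0.6)$, $(1,0)$, $(1,1)$ the left side is less than $1.18$, $1.32$, $1.43$, $1.742$. The relevant right sides are at least $1.19$, $1.34$, $1.49$, $1.748$.

\begin{prop}\label{Pexp}
There is an absolute constant $C_3$ with the following property. Let $0<\lambda<1$, and let $\eps$ be small and $K$ large depending on $\lambda$. Then for $M\ge\lambda K$
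$$\sup_w\|w\chi P_{>M}a\|_{L^2}+\|\chi P_{>M}a\|_{L^2L^6}\le K^{C_3}.$$
\end{prop}
\begin{proof}
Choose $\zeta_1\in C_0^\infty((-1,1))$ with $\sum_{k\in{\mathbb Z}}\zeta_1(\cdot-k)=1$. For $k\ge0$ let $Q_k$ be the time multiplier with symbol $\zeta_1(|\nu|^{1/2}-k)$. For $k\ge1$ its kernel is $O(k\la kt\ra^{-10})$, and $Q_ka=0$ for $k>2K$. Let $B\in{\mathbb N}$ be a large and $\sigma_0>0$ a small absolute constant. For $0\le\sigma\le\sigma_0$ put
$$h(k)=\sigma K(k/K)^\alpha,\qquad\tau_k=K^B2^{\lfloor h(k)\rfloor},\qquad y=y(\sigma)=1+\max_{K^c\le k\le2K}\|Q_ka\|_{Y_{\tau_k}},$$
where $3c=1-1/\alpha$. For $k\le K^{3c}$ we have $\tau_k=K^B$, so these $k$ are covered by Lemma \ref{Lpol}. The same holds for all $k$ if $\sigma=0$.

Fix an integer $n\in[K^{3c},2K]$. Then $Q_na=Qu$, where $Q=Q_nP_{\le K}$ localizes at the dyadic $M$ with $M\le n<2M$. We shall apply Proposition \ref{PB} with $\tau=\tau_n$. As $h(n)\lesssim\sigma_0n$, we have $\eta\lesssim\sigma_0^{1/4}$ for large $K$. Write
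$$a=b+\sum_{\sqrt n-1\le k\le2K}a_k,\qquad b=P_{\le\sqrt n}a,\quad a_k=P_{>\sqrt n}Q_ka .$$
Here $k\ge K^c$, so $\|a_k\|_{Y_{\tau_k}}\lesssim y$. Expand $|a|^2a$ into $O(K^3)$ products. Let $H$ be the sum of those whose time frequencies have distance at least $1$ from the support of the symbol of $Q_n$. By Lemma \ref{LR} it remains to consider the other products, multiplied by $\chi$. Let $n_1\ge n_2\ge n_3$ be the indices of the factors in such a product, where $b$ has index $0$. The time frequencies of $b$ are at most $2n$, so
\begin{equation}\label{supp}
(n_1^2+n_2^2+n_3^2)^{1/2}\ge n-C .
\end{equation}
Each product contains a factor $a_k$. By (\ref{abd}) and (\ref{isw}) it satisfies the pointwise bound required for type (I), and so do its parts below.

{\bf Case 1:} Two factors equal $b$. Then $|n_1-n|\le C$, so there are $O(1)$ such products. Since $h'\lesssim1$ on $[0,2K]$, we have $\tau_{n_1}\sim\tau_n$. These products are of type (I) and have total size $O(y)$.

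In the remaining products we split each $a_{n_i}=\phi_i+\rho_i$, where $|\phi_i|,|\rho_i|\le|a_{n_i}|$ and $\|\phi_i\|_{A_{\tau_{n_i}}}+\|\rho_i\|_R\lesssim y$.

{\bf Case 2:} The term contains a factor $\rho_i$. One of the other factors is bounded by some $|a_k|$, and the third by a multiple of a weight. Split $a_k=\phi'+\phi''$ as in (\ref{tiny}). Since $\chi\rho_i$ is also bounded by a multiple of a weight,
$$\|\chi\rho_ia_k\|_{L^2}\le\|\rho_i\|_{L^2L^6}\|\phi'\|_{L^\infty L^3}+\|\chi\rho_i\phi''\|_{L^2}\le K^{C-B/6}y+K^C .$$
So the term is of type (I), and its size obeys this bound.

{\bf Case 3:} Up to conjugation the term is $\chi\phi_1\phi_2b$ or $\chi\phi_1\phi_2\phi_3$. Put $x_i=\min(n_i,n)$ and $T_i=\tau_{x_i}$, except that $T_3=1$ if the third factor is $b$. Then $[\phi_i]_{T_i}\le K^Cy$. Define
$$T_*=\max\{T_1T_2^{1/3},(T_1T_2)^{1/2+\beta}\}\,T_3^{1/4}.$$
Let $J$ have length $S$. We use either $L^2L^6\times L^\infty L^3$ or $L^4\times L^4$, and find that $\|\phi_1\phi_2\|_{L^2(J\times\R^3)}$ is at most $K^Cy^2$ times
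\begin{align*}
&S^{1/2}\min\{T_1^{-1/2}T_2^{-1/6},(T_1T_2)^{-1/4-\beta/2}\}&&\mbox{if }S\ge T_1,\\
&(S/T_1)^\beta T_2^{-1/6}&&\mbox{if }S\le T_1 .
\end{align*}
The first expression equals $T_3^{1/8}(S/T_*)^{1/2}$. The second is at most $T_3^{1/8}(S/T_*)^\beta$, because $T_*\le T_1T_2^{1/2}T_3^{1/4}$. The numbers $x_i$ still satisfy (\ref{supp}), so (\ref{num}) gives $T_*\gtrsim K^{B/3}\tau_n$. Hence
$$T_3^{-1/8}\|\phi_1\phi_2\|_{\tau_n,2}\le K^Cy^2(\tau_n/T_*)^\beta\le K^{C-B/13}y^2 .$$
Thus $\chi\phi_1\phi_2b$ is of type (I) with this size. The term $\chi\phi_1\phi_2\phi_3$ is of type (II), with $v=\phi_3/(K^Cy)$ and $\mu=T_3^{-1/6}$, and has size at most $K^{C-B/13}y^3$.

Altogether $\Gamma_1\lesssim y+K^C+K^{C-B/13}y^2$ and $\Gamma_2\le K^{C-B/13}y^3$. The constants do not depend on $B$ or $\sigma$. We fix $\sigma_0$ small. As long as $y^3\le K^{B/13}$, Proposition \ref{PB} and Lemma \ref{Lpol} give
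$$y\le\tfrac12y+K^Cy^{1/2},$$
and hence $y\le K^{C_2}$ with an absolute constant $C_2>C_1$. Now fix $B\ge39(C_2+1)$. We have shown that $y\le K^{C_2+1}$ implies $y\le K^{C_2}$. We know that $y(0)\le K^{C_2}$, and $y$ changes by a bounded factor when $\sigma$ increases by at most $1/K$. By induction $y(\sigma_0)\le K^{C_2}$.

For $\sigma=\sigma_0$ and $k\ge\lambda K-1$ we have $\tau_k\ge e^{2\eps K}\ge T$, if $\eps$ is small depending on $\lambda$. Summation over these $k$ proves the proposition.
\end{proof}

\section{Estimates for the modified energy}
We now improve (\ref{H}) and complete the proof of Proposition \ref{AP}. Here $o(1)$ denotes a quantity which tends to zero as $\eps\to0$ and $K\to\infty$. For dyadic $M$ put
$$y_M=\|P_{>M}u\|_X .$$
Let $\lambda$ be a small power of $1/4$, to be chosen depending only on $C_3$. For $M\ge\lambda K$ we have $\eta_M=o(1)$, so Lemma \ref{LS}(a) applies and $y_M$ is finite.

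{\bf 1.} We first show that
\begin{equation}\label{mid}
Ky_M\lesssim\delta^2+o(1)\qquad\mbox{for }K/16\le M\le K/2 .
\end{equation}
Let $4\lambda K\le M\le K/2$. Put $a'=P_{\le M/4}a$ and $\psi=a-a'=P_{>M/4}u-r$. We apply Lemma \ref{LS}(a) to the decomposition
$$F(u)=F(a')+(F(u)-F(a))+(F(a)-F(a')).$$
The data contribute $O(\eps/M)$ to $y_M$. The term $F(a')$ contributes $O(M^{-2})$, by (\ref{bdry}) with $d\sim M^2$ and $\|F(a')\|_{L^\infty L^2}\lesssim1$. The second term contributes $O((\delta^2+o(1))/K)$ by (\ref{Fr}). For the third term, (\ref{Fd}) and Proposition \ref{Pexp} give the rough bound
\begin{equation}\label{rough}
y_M\lesssim K^{C_3}.
\end{equation}

To improve it, let $b=P_{\le\sqrt K}a$ and $m=a-b$. Let $L=F'(b)$ be the real-linear derivative. Then
$$|F(a)-F(a')-L\psi|\lesssim(\kappa+|a|+|b|+|\psi|)\,g,\qquad g=(|m|+|\psi|)|\psi| .$$
By (\ref{isw}) and $\kappa^2T\le1$, this remainder contributes $O(\|\chi g\|_{L^2})$. We split each of the factors $m$ and $\psi$ in the bracket as $\phi'+\phi''$, according to (\ref{tiny}). For large $B$, Proposition \ref{Pexp} gives $\|\chi\phi'\psi\|_{L^2}\le K^{-2}$. By (\ref{abd}), $\|\phi''\|_{L^\infty L^p}\lesssim K^{-1/8}$ for $2\le p\le4$. We interpolate with the $L^2L^6$-bound in (\ref{tiny}). For a small absolute $\theta>0$ this gives
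$$\|\phi''\|_{L^{2/\theta}L^{3/(1-\theta)}}\lesssim K^{C\theta-(1-\theta)/8}\le K^{-1/10}.$$
We now fix the pair in the definition of $X$ by $1/q_0=(1-\theta)/2$. H\"older's inequality yields
$$\|\chi g\|_{L^2}\lesssim K^{-2}+K^{-1/10}\|\psi\|_X,\qquad\|\psi\|_X\le y_{M/4}+K^{-1}.$$

It remains to treat $\chi L\psi$. If $k$ is the kernel of $P_{\le M}$, which is real, then
\begin{align*}
P_{>M}(\chi L\psi)(t)={}&\chi LP_{>M}\psi(t)+\int k(s)\chi(t)\big(L(t)-L(t-s)\big)\psi(t-s)\,ds\\
&+\int k(s)\big(\chi(t)-\chi(t-s)\big)L(t-s)\psi(t-s)\,ds .
\end{align*}
Since $P_{>M}=P_{>M/4}P_{>M}$, we may apply Lemma \ref{LS}(a) with $M/4$ to each of the three terms. In the first, $P_{>M}\psi=P_{>M}u-r$ and $|L|\lesssim\kappa^2+|b|^2$, so it contributes $o(1)(y_M+K^{-1})$. In the second,
$$|L(t)-L(t-s)|\lesssim(\kappa+|b(t)|+|b(t-s)|)\,|b(t)-b(t-s)| .$$
By (\ref{isw}), $b(t)-b(t-s)$ is $O(K|s|\la s\ra)$ times a weight, and $b(t-s)$ is $O(\la s\ra)$ times a weight. So this term contributes $O(KM^{-2}\|\psi\|_X)$. The third term has norm $O(M^{-2})$ in $L^1L^2$, because $\|L\psi\|_{L^\infty L^2}\lesssim1$. After absorbing $o(1)y_M$ we arrive at
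$$y_M\le(C\delta^2+o(1))K^{-1}+K^{-1/11}y_{M/4}.$$
We iterate this $\lceil11(C_3+2)\rceil$ times, which determines $\lambda$, and then use (\ref{rough}). This proves (\ref{mid}).

{\bf 2.} Next let $M\ge K$. Put $u'=P_{\le M/4}u=a'+r'$, where $a'=P_{\le M/4}a$ and $r'=P_{\le M/4}r$. Then
$$|F(u)-F(u')|\lesssim(\kappa^2+|a|^2+|a'|^2+|r|^2+|r'|^2)|P_{>M/4}u| .$$
By Lemma \ref{LS}(a) this contributes $O((\delta^2+o(1))y_{M/4})$ to $y_M$. For $F(u')$ we use (\ref{bdry}) with $d\sim M^2$, and Bernstein's inequality in time:
\begin{align*}
\|\chi_dF(u')\|_\cN&\lesssim M^{-2}+M^{-7/5}\|r'\|^2_{L^\infty L^5}\|r'\|_{L^\infty L^{10/3}}\\
&\lesssim M^{-2}+\delta^2\sum_{K\le M'<M}(M'/M)^{3/5}y_{M'} .
\end{align*}
Therefore
$$y_M\lesssim\|\widehat{u_0}\|_{L^2(|\xi|\ge M)}+M^{-2}+(\delta^2+o(1))\sum_{K/4\le M'<M}(M'/M)^{3/5}y_{M'} .$$
For $M=K$, (\ref{data}) and (\ref{mid}) give
\begin{equation}\label{rX}
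K\|r\|_X\lesssim\delta^2+o(1).
\end{equation}
Next we multiply by $M^{1/2}$ and take the $\ell^2$-norm over $K\le M\le M_1$. Since $3/5>1/2$ and $\delta$ is small, the terms with $M'\ge K$ can be absorbed. Letting $M_1\to\infty$ we get $\sum_{M\ge K}My_M^2\lesssim\eps^2+K^{-1}$. The Littlewood-Paley and Bernstein inequalities in time then give
\begin{equation}\label{r5}
\|r\|_{L^5}^2\lesssim\sum_{M>K}\|P_Mu\|^2_{L^5}\lesssim\sum_{M>K}M\|P_Mu\|^2_{L^{20/9}L^5}\lesssim\eps^2+K^{-1}.
\end{equation}

{\bf 3.} We turn to the almost conservation law. Write $P=P_{\le K}$, and now put $b=P_{\le K/16}u$ and $h=u-b$. Then $a=b+Ph$, and $K\|h\|_X\lesssim\delta^2+o(1)$ by (\ref{mid}). Let $\la\cdot,\cdot\ra$ be the real scalar product of $L^2(\R^3)$. For $0\le T'\le T$, (\ref{eqa}) gives
$$E(a(T'))-E(a(0))=2\int_0^{T'}\la F(b+Ph)-P(\chi F(b+h)),\,b_t+\partial_tPh\ra\,dt .$$
We expand in powers of $h$.

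{\bf a.} The terms which contain $F(b)$. As $PF(b)=F(b)$, they add up to $\la P((1-\chi)F(b)),a_t\ra$. For $t\in[0,T]$ the first factor has $L^2$-norm $O(\la K^2{\rm dist}(t,\{0,T\})\ra^{-2})$, and $\|a_t\|_2\lesssim K$. So the integral is $O(K^{-1})$.

{\bf b.} The term $\la F'(b)Ph-P(\chi F'(b)h),b_t\ra$. Even if the factors are taken at different times,
$$|\la F'(b)h,b_t\ra|\lesssim\|h\|_{L^\infty L^2}\big(\|b\|^2_{L^\infty L^6}\|b_t\|_{L^\infty L^6}+\kappa^2\|b_t\|_{L^\infty L^2}\big)\lesssim K .$$
As in a., replacing $\chi$ by $1$ changes the integral by $O(K^{-1})$. The time frequencies of $b$ are at most $K^2/128$, so the contribution of $P_{\le K/2}h$ then cancels. What remains is a function of $t$ of size $O(K)$ with frequencies $|\nu|\ge K^2/8$. Its integral over any interval is $O(K^{-1})$.

{\bf c.} Every other term is $K^2$ times an average of integrals of four factors, taken at times in $[0,T]$. Two of the factors are translates of $h$, $Ph$ or $K^{-2}\partial_tPh$, up to conjugation. By (\ref{isw}) and $h=P_{>K/16}a+r$, each of the other two is bounded by a sum of $C\kappa$, a bounded multiple of a weight, and a function of norm $O(\delta)$ in $L^5$. The product of a factor of the first kind and one of the second kind has $L^2$-norm $O(\|h\|_X)$. So these terms are $O(K^2\|h\|_X^2)$.

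We conclude that
\begin{equation}\label{acl}
\sup_{0\le t\le T}|E(a(t))-E(a(0))|\lesssim\delta^4+o(1).
\end{equation}
Moreover $a(0)=\Pi_{\le4K}(u_0-r(0))+\Pi_{>4K}a(0)$. Hence $\|a(0)\|_\cE\lesssim\delta^2+o(1)$ by (\ref{data}), (\ref{rX}) and (\ref{ell}). On $[0,T]$ we have $|\frac d{dt}\|a\|_2^2|\lesssim\|a\|_\cE\|a_t\|_{\cE'}\lesssim1$, so $\kappa^2\|a\|_2^2$ grows by at most $C\kappa^2T\le C\eps$. Since $\|a\|_4^4\lesssim E(a)+\kappa^2\|a\|_2^2$, (\ref{acl}) implies
\begin{equation}\label{aE}
\sup_{0\le t\le T}\|a(t)\|_\cE\lesssim\delta+o(1).
\end{equation}

{\bf 4.} Choose $\delta$ small, then $\eps$ small and $K_0$ large. By (\ref{rX}), (\ref{r5}) and (\ref{aE}), hypothesis (\ref{H}) implies the same three bounds with the right sides halved.

We apply this with any $T'\in[0,T]$ in place of $T$. For $T'=0$ the extended function is $e^{it\Delta}u_0$, and (\ref{H}) follows from (\ref{data}), Lemma \ref{LS}(a) and the Strichartz estimates. The extensions belonging to $T'<T''$ differ by $D(1_{[T',T'']}F(u))$, and $F(u)\in L^1([0,T],H^{1/2})$. So the three quantities in (\ref{H}) are finite and continuous in $T'$. For the last two this follows from Lemma \ref{LS}(a) and the Strichartz estimates. For the first it follows from Bernstein's inequality and the first inequality in (\ref{ell}), which does not use (\ref{H}). By continuity (\ref{H}) holds for $T'=T$. Since $\cE\subset L^5$,
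$$\|u\|_{L^5([0,T]\times\R^3)}\le\|a\|_{L^5([0,T]\times\R^3)}+\|r\|_{L^5}\lesssim T^{1/5}+1 .$$
This proves Proposition \ref{AP}, and with it Theorems \ref{T1} and \ref{T2}. \qed

\end{document}
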